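# Algebraicity of elliptic gamma values for complex cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bergeron, Charollois and García conjectured that certain values of the elliptic gamma function are independent of an auxiliary element and are units in ray class fields of complex cubic fields. Gray proved the independence for all but finitely many smoothing primes, and Zhang removed that restriction. We prove that these values are algebraic numbers, for every complex cubic field and every conductor. Consequently $\exp\zeta_{\mathfrak f}'(\mathfrak b,0)$ is algebraic for every partial zeta function of a complex cubic field, as Stark's conjecture predicts.

## 1. Introduction

### 1.1. The values

Let $K\subset\mathbb C$ be a complex cubic field, embedded by a non-real embedding. Write $x_{\mathbb R}$ for the real conjugate of $x\in K$, and put $e(z)=e^{2\pi iz}$. A *lattice* is a subgroup of $K$ that is free of rank 3. It is not discrete in $\mathbb C$, so a meromorphic function periodic under it is constant.

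Fix $\mathbf v$ spanning the kernel of $K\otimes\mathbb R\to\mathbb C$. A nonzero $\mathbb Q$-linear form $a$ on $K$ has the shape $\operatorname{Tr}(\xi\,\cdot)$, so $a(\mathbf v)\ne0$. Call $a$ *positive* if $a(\mathbf v)>0$. For the appropriate sign of $\mathbf v$, this is the orientation condition of [BCG, G].

Let $L$ be a lattice, let $a,b$ be independent positive forms, and let $\gamma$ generate $L\cap\ker a\cap\ker b$. The real form $\operatorname{Im}(\cdot/\gamma)$ kills $\gamma$ and $\mathbf v$. So there is exactly one sign of $\gamma$ for which
$$\operatorname{Im}(\delta/\gamma)=s_2\,b(\delta)-s_1\,a(\delta),\qquad s_1,s_2>0.\tag{1}$$
With this sign, the elliptic gamma function of [FHRZ] is
$$\Gamma_{a,b}(w;L)=\frac{\prod_{a(\delta)>0\ge b(\delta)}\bigl(1-e((w-\delta)/\gamma)\bigr)}{\prod_{a(\delta)\le0<b(\delta)}\bigl(1-e((\delta-w)/\gamma)\bigr)},\qquad \delta\in L/\mathbb Z\gamma.\tag{2}$$
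It is a finite product of Ruijsenaars' elliptic gamma functions. It is meromorphic of finite order, $\gamma$-periodic, and finite and nonzero on $\mathbb Q\gamma$. Also $\Gamma_{b,a}=\Gamma_{a,b}^{-1}$.

Let $\varepsilon\neq1$ be a unit of norm 1 preserving lattices $L\subset V$, where $V/L$ is cyclic of order $N$. Call $h\in K^\times$ *admissible* if
$$\varepsilon h\equiv h\pmod L\qquad\text{and}\qquad V=L+(V\cap\mathbb Qh).$$
Let $a$ be the unique positive form with $a(L)=\mathbb Z$ and $a(h)=a(\varepsilon^{-1}h)=0$. Put $b=a\circ\varepsilon^{-1}$ and
$$\mathbf\Gamma(h)=\frac{\Gamma_{a,b}(h;V)}{\Gamma_{a,b}(h;L)^N}.$$

The numbers $\mathbf\Gamma_{\mathfrak a,h}(L)$ of [BCG] are the following *arithmetic case*:

- the narrow ray class field $K(\mathfrak f)$ is totally complex, and $L=\mathfrak f\mathfrak b^{-1}$ with $\mathfrak b$ prime to $\mathfrak f$;
- $V=\mathfrak a^{-1}L$, where $\mathfrak a$ has prime norm $N\nmid6\,\mathrm N\mathfrak f$;
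- $\varepsilon$ generates the positive units congruent to 1 modulo $\mathfrak f$, with $\varepsilon_{\mathbb R}<1$;
- $h\equiv1\pmod L$.

### 1.2. Previously known results

Bergeron, Charollois and García conjectured that $\mathbf\Gamma_{\mathfrak a,h}(L)$ is independent of $h$ and is a unit of $K(\mathfrak f)$ obeying a reciprocity law. They showed that admissible $h$ exist, and proved the limit formula [BCG, Theorem 3.2]
$$\zeta'_{\mathfrak f}(\mathfrak{ab},0)-N\zeta'_{\mathfrak f}(\mathfrak b,0)=\log|\mathbf\Gamma_{\mathfrak a,h}(\mathfrak{fb}^{-1})|^2.\tag{3}$$

Gray [G] proved that $\mathbf\Gamma(h)$ depends only on $h$ modulo $L$ when $N$ is prime to $6\operatorname{disc}(\chi_\varepsilon)$, where $\chi_\varepsilon$ is the characteristic polynomial of $\varepsilon$.

Zhang [Z], using work of Morain [M], proved the independence in the whole arithmetic case. He also proved Stark's rank-one conjecture for extensions of $K$ inside $K\mathbb Q^{\mathrm{ab}}$, under a condition on the set of omitted primes. In such cases he deduced that $|\mathbf\Gamma_{\mathfrak a,h}(L)|$ is the absolute value of a unit.

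For real quadratic fields, Radchenko and Wheeler [RW] proved that the conjectural Stark units are algebraic; see [Z, §1] for later progress in that case. For complex cubic fields, as far as I know, neither $\mathbf\Gamma_{\mathfrak a,h}(L)$ nor its absolute value was known to be algebraic in general.

### 1.3. New results

**Theorem A.** *Let $\varepsilon\ne1$ be a unit of norm 1 preserving a lattice $L$. Let $a$ be positive with $a(L)=\mathbb Z$, and let $b=a\circ\varepsilon^{-1}$. If $h\in\ker a\cap\ker b$ and $\varepsilon h\equiv h\pmod L$, then*
$$\Gamma_{a,b}(h;L)/\Gamma_{a,b}(0;L)\in\overline{\mathbb Q}^\times.$$

**Theorem B.** *Let $h$ be admissible.*

1. *For every $N$, the number $\mathbf\Gamma(h)$ is algebraic. In particular, all the numbers $\mathbf\Gamma_{\mathfrak a,h}(L)$ are algebraic.*
2. *If $(N,6)=1$, this algebraic number depends only on $h$ modulo $L$.*

**Corollary C.** *For every complex cubic field, every conductor $\mathfrak f$ and every narrow ray class $\mathfrak b$, the number $\exp\zeta'_{\mathfrak f}(\mathfrak b,0)$ is algebraic. If $\chi$ is a primitive ray class character ramified at the real place, then $L'(0,\chi)$ is transcendental.*

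Theorem A, Theorem B(1) and Corollary C are the main new results. Theorem B(2) removes the discriminant hypothesis from Gray's general lattice theorem; its arithmetic case is Zhang's. I do not prove that the values are units, that they lie in $K(\mathfrak f)$, or the reciprocity law.

### 1.4. Method

The overall plan follows [RW]: find finite polynomial identities among the values, then prove that they are rigid. The identities and the rigidity argument used here are different.

Section 3 encodes the failure of algebraicity in a function $\nu:K/L\to\mathbb C^\times/\overline{\mathbb Q}^\times$. Sections 4 and 5 prove an orthogonality relation, a weighted sum over the fixed points of $\varepsilon$ and of $-\varepsilon$ on $K/L$. It is a finite analogue of the Spiridonov–Warnaar inversion formula [SW]. In Section 6, Jacobi's formula for the derivative of a determinant turns this relation into $\nu=0$. Section 7 deduces Theorem B and Corollary C.

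## 2. Preliminaries

In Sections 2–6 we use the setting of Theorem A and put $q=\varepsilon^{-1}$, so that $b(w)=a(qw)$. Since $\Gamma_{b,a}=\Gamma_{a,b}^{-1}$, we may assume $q_{\mathbb R}>1$. Evaluating (1) at $\mathbf v$ gives
$$s_1=q_{\mathbb R}s_2>s_2.\tag{4}$$

Let $H=L\cap\ker a$. It is a period lattice in $\mathbb C$, because $a(\mathbf v)\ne0$. Fix $t\in L$ with $a(t)=1$, so that $L=H\oplus\mathbb Zt$. Let $\sigma$ and $Z=\sigma'/\sigma$ be the Weierstrass functions of $H$. For $\omega\in H$,
$$\sigma(x+\omega)=\pm e^{\eta(\omega)(x+\omega/2)}\sigma(x),\qquad Z(x+\omega)=Z(x)+\eta(\omega),\tag{5}$$
where $\eta$ is additive and the sign depends only on $\omega$ modulo $2H$.

For a nonzero meromorphic function $F$ and $m\in\mathbb Z$, define $(F)_m$ by $(F)_0=1$ and $(F)_{m+1}(x)=(F)_m(x)F(x+mt)$. For an additively valued function $\psi$, write $\nabla_\lambda\psi=\psi(\cdot+\lambda)-\psi$ and $(\psi\circ u)(w)=\psi(uw)$.

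A *divisor* is any function $D:K\to\mathbb Z$. It is *tame* if $\sum_{|w|\le r}|D(w)|$ is finite and grows at most polynomially in $r$. By Hadamard's theorem, a tame divisor is the divisor of a meromorphic function of finite order, unique up to the exponential of a polynomial.

Let $d$ be the indicator function of $\{w\in L:a(w)\le0\}$. It is not tame. It satisfies
$$d(w)-d(w+t)=1_H(w),\qquad d(w)+d(t-w)=1_L(w).\tag{6}$$
The function $f=\Gamma_{a,b}(\cdot\,;L)$ has divisor $d\circ q-d$.

**Lemma 1.** *Let $a_1,a_2$ be positive forms, $M$ a lattice and $C>0$. A bounded divisor supported on $\{w\in M:a_1(w)\le C,\ a_2(w)\ge-C\}$ is tame.*

*Proof.* Write $K\otimes\mathbb R=\mathbb R\mathbf v\oplus\mathbb C$. If $|w|\le r$, the two inequalities bound the $\mathbf v$-coordinate of $w$ from above and below by $O(r)$. So there are $O(r^3)$ such points. ∎

**Lemma 2** (cf. [FHRZ]). *For $\lambda\in L$ there is a polynomial $Q_\lambda$ of degree at most 2 such that*
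$$f(w+\lambda)=e^{Q_\lambda(w)}\frac{(\sigma)_{a(\lambda)}(w)}{(\sigma)_{b(\lambda)}(qw)}f(w).$$

*Proof.* Translation by $\lambda$ translates the two quadrants in (2). A quadrant and its translate differ by finitely many points and half-lines of $L/\mathbb Z\gamma$. The product over a half-line is entire of order at most 2. Hence $f(w+\lambda)/f(w)$ has order at most 2. The sigma quotient also has order at most 2, and by (6) it has the same divisor. Apply Hadamard's theorem. ∎

## 3. The obstruction to algebraicity

Let $\mathcal T=\mathbb C^\times/\overline{\mathbb Q}^\times$, written additively. It is a $\mathbb Q$-vector space. Write $[z]$ for the class of $z\in\mathbb C^\times$.

For functions $K\to\mathcal T$, write $\psi\sim\psi'$ if $\psi-\psi'$ is a polynomial in the three rational coordinates of $K$, with coefficients in $\mathcal T$. A polynomial that is periodic under a lattice is constant.

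**Lemma 3.** *Let $M\subset K$ be a finitely generated subgroup. If $\nabla_\lambda\psi\sim0$ for all $\lambda\in M$, then $\psi\sim\phi$ for an $M$-periodic function $\phi$.*

*Proof.* Extend a basis $\lambda_1,\lambda_2,\dots$ of $M$ to a basis of $K$. Suppose that $\psi$ is periodic under $\lambda_1,\dots,\lambda_{i-1}$. Then $\nabla_{\lambda_i}\psi$ is a polynomial independent of the first $i-1$ coordinates. It equals $\nabla_{\lambda_i}\Pi$ for another such polynomial $\Pi$. Replace $\psi$ by $\psi-\Pi$ and continue. ∎

For a nonzero meromorphic function $F$ and $w\in K$, let $[F](w)\in\mathcal T$ be the class of the leading Laurent coefficient of $F$ at $w$. For a tame divisor $D$, put $\langle D\rangle=[F]$, where $F$ has finite order and divisor $D$. Up to $\sim$, this is well defined and additive. It commutes with substitutions $w\mapsto\alpha w+\beta$ for $\alpha\in K^\times$ and $\beta\in K$, because $[\alpha]=0$.

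A *frame* for a divisor $D$ is a triple $(M,u,\theta)$ consisting of a lattice $M=qM$, a power $u=q^j$ with $j\ge1$, and a function $\theta:K\to\mathcal T$, such that:

- $D\circ u-D$ is tame;
- for each $\lambda\in M$, the divisor $\nabla_\lambda D$ is tame and $\nabla_\lambda\theta\sim\langle\nabla_\lambda D\rangle$.

Given a frame, put
$$\psi=\langle D\circ u-D\rangle-\theta\circ u+\theta.\tag{7}$$
Since $\nabla_\lambda(D\circ u)=(\nabla_{u\lambda}D)\circ u$, and likewise for $\theta$, we have $\nabla_\lambda\psi\sim0$ for $\lambda\in M$. Thus $\psi\sim\phi$ for an $M$-periodic $\phi$, unique up to a constant. Every $u$-orbit in $K/M$ is finite. Define
$$\nu_D(w)=\frac1j\cdot\bigl(\text{mean of $\phi$ over the $u$-orbit of $w$ in $K/M$}\bigr).$$

**Lemma 4.** *Up to additive constants, $\nu_D$ is independent of the frame, is additive in $D$, and commutes with substitutions $w\mapsto\alpha w+\beta$ over $K$. It is constant if $D$ is tame or $D=1_L$.*

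*Proof.* Shrinking $M$ changes nothing. Replacing $u$ by $u^m$ replaces $\phi$ by $\sum_{i=0}^{m-1}\phi\circ u^i$, and so leaves $\nu_D$ unchanged. Hence we may give any two frames the same $M$ and $u$. By Lemma 3, two choices of $\theta$ then differ by a polynomial plus an $M$-periodic function $\theta_0$. This changes $\phi$ by a constant plus $\theta_0-\theta_0\circ u$, whose orbit means vanish. Independence and additivity follow.

For $D\circ\alpha$, use the frame $(\alpha^{-1}M,u,\theta\circ\alpha)$.

For $D(\cdot+\beta)$, choose $u$ with $\lambda=\beta-u\beta\in M$ and use $\theta(\cdot+\beta)$. Since $uw+\beta=u(w+\beta)+\lambda$, the new function (7) is, up to $\sim$,
$$\psi(w+\beta)+\bigl(\langle\nabla_\lambda D\rangle-\nabla_\lambda\theta\bigr)(u(w+\beta))\sim\psi(w+\beta).$$
Translation by $\beta$ commutes with $u$ on $K/M$, which gives the claim.

For tame $D$ take $\theta=\langle D\rangle$. For $1_L$ take $\theta=0$. ∎

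We now construct a frame for $d$. By (5) and Lemma 3, there is an $H$-periodic function $\varsigma\sim[\sigma]$. Since $\mathbb Zt$ acts freely on $K/H$, there is an $H$-periodic $\theta$ with $\theta(w)-\theta(w+t)=\varsigma(w)$. By (6), $(L,q,\theta)$ is a frame for $d$.

We have $d(w)+d(-w)=1_L(w)+1_H(w)$, and $1_H$ is tame. So $\nu_d(w)+\nu_d(-w)$ is constant. Let
$$\nu:K/L\to\mathcal T$$
be the unique **odd** function that differs from $\nu_d$ by a constant. Replacing $q$ by $q^j$ in the whole construction replaces $\nu$ by $j\nu$.

**Lemma 5.** *If $\alpha L\subset L$ and $\alpha_{\mathbb R}>0$, then*
$$\sum_{y\in\alpha^{-1}L/L}\nu(w+y)=\nu(\alpha w).$$

*Proof.* Choose representatives $y$. The form $a\circ\alpha$ is positive, so $\sum_yd(w+y)-d(\alpha w)$ is tame by Lemma 1. By Lemma 4 the two sides differ by a constant. Both vanish at $w=0$, since $\nu$ is odd. ∎

**Lemma 6.** *If $\nu=0$, then Theorem A holds.*

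*Proof.* For the frame above, $\phi=[f]-\theta\circ q+\theta+\Pi$ with $\Pi$ a polynomial. For $w\in\mathbb Zh$ we have $qw-w\in L\cap\ker a=H$. Hence $\theta(qw)=\theta(w)$, and
$$\nu_d(w)=\phi(w)=[f](w)+\Pi(w).$$
So $[f(nh)]+\Pi(nh)$ is independent of $n\in\mathbb Z$. The first term is periodic in $n$, because $h\in\mathbb Q\gamma$. The second is then a periodic polynomial in $n$, hence constant. Thus $[f(h)]=[f(0)]$. ∎

## 4. Balanced products and their values at fixed points

Consider the group
$$\mathcal C=\{(x,y)\in(\mathbb C/H)^2:y\equiv qx\pmod L\}.$$
The map $(w,m,n)\mapsto(w+mt,\ qw+nt)$ identifies $\mathcal C$ with $(\mathbb C\times\mathbb Z^2)/\Omega$, where
$$\Omega=\{(\lambda,-a(\lambda),-b(\lambda)):\lambda\in L\}.$$
This makes $\mathcal C$ a finite disjoint union of cylinders $\mathbb C/\mathbb Z\gamma$, with local coordinate $w$. Let $T_1$ and $T_2$ act on functions by $x\mapsto x+t$ and $y\mapsto y+t$ respectively.

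A tuple $p=(p_i)$ in $K$ is *balanced* if it has even length, $\sum p_i=0$, and $qp_i\equiv p_{\pi(i)}\pmod L$ for some permutation $\pi$. Put
$$B(x)=\prod_i\sigma(x+p_i),\qquad R(x)=\frac{B(x)}{B(-x)}=\prod_i\frac{\sigma(x+p_i)}{\sigma(x-p_i)},$$
$$D(x)=\sum_i\bigl(d(x+p_i)-d(x-p_i)\bigr),\qquad n_p(x)=\#\{i:p_i\equiv x\bmod L\}.$$
We write $R^p$ and $D^p$ when the tuple varies. By (5) and (6), $R$ is elliptic, $R(x)R(-x)=1$, and
$$\operatorname{ord}_xR=D(x)-D(x+t),\qquad D(t-x)+n_p(-x)=D(x)+n_p(x).\tag{8}$$

**Lemma 7.** *Let $p,p'$ be balanced, with $p_i'\equiv p_i\pmod L$. There is an elliptic function $g$ with*
$$R^{p'}(x)=R^p(x)\frac{g(x+t)}{g(x)},\qquad \operatorname{div}g=D^p-D^{p'},\qquad g(t-x)=g(x).$$

*Proof.* Suppose first that all $p_i'-p_i$ lie in $H$. By (5), the $i$-th factor of $R$ is multiplied by $e^{2\eta(p'_i-p_i)x}$. These factors have product 1, so $g=1$ works. By composing such changes, it remains to treat $p'=(p_1+t,p_2-t,p_3,\dots)$. For this, take
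$$g(x)=\frac{\sigma(x+p_1)\,\sigma(x-p_1-t)}{\sigma(x+p_2-t)\,\sigma(x-p_2)}.\qquad∎$$

**Lemma 8.** *For balanced $p$, there is a meromorphic function $k\neq0$ on $\mathcal C$, unique up to a scalar, with*
$$T_1k=R(x)\,k,\qquad T_2k=R(y)^{-1}k.\tag{9}$$
*It satisfies $\operatorname{ord}_{(x,y)}k=D(y)-D(x)$ and $k(t-x,t-y)=k(x,y)$. The function $k(w,qw)$ has finite order.*

*Proof.* The operators $T_1,T_2$ permute the components transitively. The ratio of two solutions restricts to an $L$-periodic function of $w$ on the identity component. This proves uniqueness.

For existence, apply Lemma 7 to $p$ and a permutation of $qp$, and put
$$k_0(w)=g(qw)\prod_i\frac{f(w+p_i)}{f(w-p_i)}.$$
If $\deg Q\le2$, then $\sum_i(Q(w+p_i)-Q(w-p_i))=2Q'(w)\sum_ip_i=0$. So Lemma 2 gives
$$k_0(w+\lambda)=k_0(w)\,\frac{(R)_{a(\lambda)}(w)}{(R)_{b(\lambda)}(qw)}.$$
Hence $k(w,m,n)=k_0(w)(R)_m(w)/(R)_n(qw)$ is $\Omega$-invariant and satisfies (9). The divisor of $k_0$ is $D\circ q-D$, and (8) gives the order formula.

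Since $R(x)R(-x)=1$, the function $k(t-x,t-y)$ also satisfies (9), so it is a multiple of $k$. As $R(0)$ is finite and nonzero, $k(t,t)=k(0,0)\in\mathbb C^\times$. So the multiple is 1. ∎

Define the finite sets
$$G_\pm=\{z\in K/L:qz=\pm z\},\qquad G_0=G_+\cap G_-,\qquad Y=(G_+\cup G_-)/\{\pm1\}.$$
The group $G_0$ is the 2-torsion subgroup of both $G_+$ and $G_-$. For $z\in G_\pm$ with representative $x\in K$, set
$$E_p(z)=\begin{cases}q^{-n_p(x)-D(x)}\,k(x,x),&z\in G_+,\\[2pt] (-q)^{-n_p(x)-D(x)}\,k(x,t-x),&z\in G_-.\end{cases}\tag{10}$$

**Proposition 9.** *Formula (10) defines a function $E_p:Y\to\mathbb C^\times$. Up to a scalar, it depends only on the multiset of classes $p_i\bmod L$, and it is multiplicative under concatenation of tuples. Moreover,*
$$[E_p(z)]=\sum_i\bigl(\nu(p_i+z)+\nu(p_i-z)\bigr)+\text{const},\tag{11}$$
*where the constant is independent of $z$.*

*Proof.* **The values are finite and nonzero.** On $G_+$ this is immediate from Lemma 8. On $G_-$ we have $n_p(x)=n_p(qx)=n_p(-x)$, so $D(t-x)=D(x)$ by (8).

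**Independence of $x$.** On $G_\pm$, replacing $x$ by $x+t$ multiplies the value of $k$ in (10) by
$$\lim_{w\to0}\frac{R(x+w)}{R(x\pm qw)}=(\pm q)^{D(x+t)-D(x)}.$$
This cancels the change in the prefactor.

**Evenness.** Represent $-z$ by $t-x$, and use (8) and the symmetry of $k$.

**Agreement on $G_0$.** Choose $x$ with $a(2x)\in\{0,1\}$. Only the $n_p(x)$ indices with $p_i\equiv x$ contribute to $D(x)$.

If $a(2x)=1$, each of them contributes $\pm1$, so $n_p(x)+D(x)$ is even. Also $t-x\equiv x\pmod H$, so the two formulas agree.

If $a(2x)=0$, an index contributes $0$ when $x+p_i\in H$, and $\pm1$ otherwise. Hence $n_p(x)+D(x)\equiv\operatorname{ord}_xB\pmod2$. By (5) with $\omega=2x$, we have $B(x-w)/B(-x-w)\to1$ as $w\to0$. Thus $R(x)=(-1)^{\operatorname{ord}_xB}$. Since $k(x,t-x)=k(x,x+t)=k(x,x)/R(x)$, the formulas agree again.

**Dependence on $p$.** Under concatenation, the functions $k$ multiply, while $D$ and $n_p$ add. The change in Lemma 7 replaces $k$ by $k\,g(x)/g(y)$. Since $g(t-x)=g(x)$, this multiplies the value of $k$ in (10) by $(\pm q)^{-\operatorname{ord}_xg}$, which cancels the change in $D$.

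**Formula (11).** Choose an $H$-periodic $\vartheta:K\to\mathcal T$ with $\vartheta(x)-\vartheta(x+t)=[R](x)$. The function $\vartheta(t-x)$ has the same property. By averaging, we may assume $\vartheta(t-x)=\vartheta(x)$. Then $(L,q,\vartheta)$ is a frame for $D$.

On points of $\mathcal C$ with coordinates in $K$, put
$$\phi=[k](x,y)-\vartheta(y)+\vartheta(x),$$
taking leading coefficients in the coordinate $w$. By (9), $\phi$ is invariant under $T_1$ and $T_2$, so it is a function of $x$ modulo $L$. Taking $y=qx$ shows that it is the periodic function attached to our frame. It is even, by the symmetry of $k$ and $\vartheta$.

For $z\in G_\pm$, the $q$-orbit of $z$ lies in $\{z,-z\}$, so $\nu_D(z)=\phi(z)$. Taking $y=x$ or $y=t-x$ gives $\phi(z)=[E_p(z)]$. Finally, Lemma 4 gives $\nu_D(z)=\sum_i(\nu(z+p_i)-\nu(z-p_i))+\text{const}$, and $\nu$ is odd. ∎

## 5. The orthogonality relation

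Define weights $\mu$ on $Y$ by requiring, for all functions $F$ on $Y$,
$$\sum_{z\in Y}\mu(z)F(z)=\frac1{2(q-1)}\sum_{z\in G_+}F(z)+\frac1{2(q+1)}\sum_{z\in G_-}F(z).\tag{12}$$
Thus $\mu$ equals $\frac1{q-1}$ on $G_+\smallsetminus G_0$, equals $\frac1{q+1}$ on $G_-\smallsetminus G_0$, and equals $\frac q{q^2-1}$ on $G_0$.

**Theorem 10.** *Let $p=(p_1,\dots,p_4)$ be balanced. Suppose that $p_i+p_j\notin L$ for all $i\ne j$, and that $2p_l\notin L$ for some $l$. Then*
$$\sum_{z\in Y}\mu(z)E_p(z)=0.$$

*Proof.* **Step 1: representatives.** Add a large positive multiple of $t$ to each $p_i$ with $i\ne l$, and adjust $p_l$ to keep the sum zero. By Proposition 9, we may therefore assume that $a(2p_i)\ge2$ whenever $2p_i\in L$.

For each $z\in K/L$, choose a representative $x_z$ such that
$$a(x_z+p_i)\ge1\ \text{ if }x_z+p_i\in L,\qquad a(x_z-p_i)\le-1\ \text{ if }x_z-p_i\in L.\tag{13}$$
If only one kind of condition occurs, this is clearly possible. If both occur, the hypothesis forces them to involve a single index $i$, with $2p_i\in L$, and $x_z=t-p_i$ works.

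By (13), $D(x_z)=-n_p(x_z)$. Hence
$$E_p(z)=k(x_z,x_z)\ \text{ on }G_+,\qquad E_p(z)=k(x_z,t-x_z)\ \text{ on }G_-.\tag{14}$$

**Step 2: a theta identity.** Put $B^\pm(x)=B(x)\pm B(-x)$. Since $\sum p_i=0$, these functions have the same multipliers as $\sigma^4$. The function $B$ is not even: it vanishes at $-p_l$, but by the hypotheses it does not vanish at $p_l$. So $B^-\ne0$. The odd entire functions with the multipliers of $\sigma^4$ form the line $\mathbb C\,\sigma^4\wp'$, and $B^-$ spans it.

Consider
$$A(x,y)=\bigl(B(x)B(-y)-B(-x)B(y)\bigr)Z(x-y)-\bigl(B(x)B(y)-B(-x)B(-y)\bigr)Z(x+y).$$
It is entire on $\mathbb C^2$, because each bracket vanishes on the poles of its factor $Z$. It is symmetric, and odd in each variable.

Under $x\mapsto x+\omega$, after division by the multiplier of $\sigma^4$, the function $A$ changes by $-\eta(\omega)B^+(x)B^-(y)$. In the same sense, the odd entire function $U=\frac14(B^+)'$ changes by $\eta(\omega)B^+$. Therefore $A+U(x)B^-(y)+B^-(x)U(y)$ is a constant multiple of $B^-(x)B^-(y)$. After adding a multiple of $B^-$ to $U$, we have
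$$A(x,y)+U(x)B^-(y)+B^-(x)U(y)=0.\tag{15}$$

**Step 3: a difference identity on $\mathcal C$.** On $\mathbb C\times\mathbb Z^2$, with $x=w+mt$ and $y=qw+nt$, put
$$\Phi_+=kZ(x-y),\qquad \Phi_-=(T_2k)Z(x+y),\qquad \Phi_1=k\frac{U(y)}{B(y)},\qquad \Phi_2=k\frac{U(x)}{B(-x)}.$$
Multiplying (15) by $k/(B(-x)B(y))$ and using (9) gives
$$(T_1T_2-1)\Phi_+-(T_1T_2^{-1}-1)\Phi_-+(T_1-1)\Phi_1-(T_2-1)\Phi_2=0.\tag{16}$$

These four functions do not yet descend to $\mathcal C$. Let $\eta_1=\eta\circ x$ and $\eta_2=\eta\circ y$, which are homomorphisms $\Omega\to\mathbb C$. Under translation by an element of $\Omega$, the four functions increase by
$$(\eta_1-\eta_2)k,\qquad(\eta_1+\eta_2)T_2k,\qquad\eta_2(1+T_2)k,\qquad\eta_1(1+T_1)k.$$
A basis of $\Omega$ is a basis of $\mathbb C^3$, because $(\gamma,0,0)\in\Omega$ and $a,b$ are independent. So each $\eta_j$ extends to a $\mathbb C$-linear form $\ell_j(w,m,n)$. Put $k_j=\ell_jk$. Then
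$$\Psi_+=\Phi_+-k_1+k_2,\qquad \Psi_-=\Phi_--T_2(k_1+k_2),$$
$$\Psi_1=\Phi_1-(1+T_2)k_2,\qquad \Psi_2=\Phi_2-(1+T_1)k_1$$
are meromorphic functions on $\mathcal C$. They still satisfy (16), since the operators applied to $k_1$ and to $k_2$ are respectively
$$-(T_1T_2-1)+(T_1-T_2)+(T_2-1)(1+T_1)=0,$$
$$(T_1T_2-1)+(T_1-T_2)-(T_1-1)(1+T_2)=0.$$

**Step 4: the poles.** By (1), the *height*
$$\operatorname{ht}(w,m,n)=-\operatorname{Im}(w/\gamma)+s_1m-s_2n$$
is a proper homomorphism $\mathcal C\to\mathbb R$. Define disjoint subsets of $\mathcal C$ by
$$S=\{x=x_z+mt\text{ for some }z\text{ and some integer }m<0\},\qquad \Sigma=\{x=x_z\text{ for some }z\}.$$
Call a meromorphic function *adapted* if the heights of its poles in $S$ are bounded above and the heights of its other poles are bounded below. We show that the four functions $\Psi$ are adapted, and we find their poles on $\Sigma$.

By Lemma 8,
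$$\operatorname{ord}_{(x,y)}k=\sum_i\bigl(d(y+p_{\pi(i)})-d(x+p_i)\bigr)+\sum_i\bigl(d(x-p_i)-d(y-p_{\pi(i)})\bigr).$$
In each bracket, one argument lies in $L$ if and only if the other does. By (6), the orders of $T_1k$, $T_2k$, $k/B(y)$ and $k/B(-x)$ are given by the same formula with $t$ added to some of the arguments. At a pole of any of these five functions, some bracket is negative. So for some $i$, one of the following holds:

- (i) $x+p_i\in L$ and $a(x+p_i)\le0\le a(y+p_{\pi(i)})$;
- (ii) $x-p_i\in L$ and $a(y-p_{\pi(i)})\le0\le a(x-p_i)$.

Points of type (i) have the form $(-p_i+mt,\,-p_{\pi(i)}+nt)$ with $m\le0\le n$. Their heights are bounded above, and they lie in $S$ by (13). Likewise, points of type (ii) have heights bounded below and lie outside $S\cup\Sigma$.

The only remaining poles come from the factors $Z(x\mp y)$. They lie on the finitely many progressions
$$\bigl(x_z+mt,\ \pm(x_z+mt)\bigr),\qquad z\in G_\pm,\quad m\in\mathbb Z.$$
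Along each one, the height increases with $m$ in steps of $s_1\mp s_2$, which is positive by (4). The point lies in $S$ exactly when $m<0$.

Thus all four functions are adapted. The functions $\Psi_1$ and $\Psi_2$ have no poles on $\Sigma$. The poles of $\Psi_\pm$ on $\Sigma$ are the points $(x_z,\pm x_z)$ with $z\in G_\pm$. By (14), the residue of $\Psi_\pm\,dw$ at such a point is $E_p(z)/(1\mp q)$.

**Step 5: integration.** For adapted $\Psi$, and $r$ not the height of a pole, put
$$I(\Psi)=\frac1{2\pi i}\int_{\operatorname{ht}=r}\Psi\,dw+\sum_{\substack{\zeta\in S\\ \operatorname{ht}\zeta>r}}\operatorname{Res}_\zeta\Psi\,dw-\sum_{\substack{\zeta\notin S\\ \operatorname{ht}\zeta<r}}\operatorname{Res}_\zeta\Psi\,dw.$$
The circles are oriented as the boundary of $\{\operatorname{ht}\le r\}$, and both sums are finite. By the residue theorem, $I$ is independent of $r$, and so it is linear.

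Translation by $(0,t)$ preserves $S$, so $I((T_2-1)\Psi_2)=0$. Translation by $(t,jt)$ maps $S$ onto $S\sqcup\Sigma$. So if $\Psi$ is adapted and has finitely many poles on $\Sigma$, then $T_1T_2^j\Psi$ is adapted and
$$I\bigl((T_1T_2^j-1)\Psi\bigr)=\sum_{\zeta\in\Sigma}\operatorname{Res}_\zeta\Psi\,dw.$$
Applying $I$ to identity (16) for the functions $\Psi$ gives
$$\frac1{1-q}\sum_{z\in G_+}E_p(z)-\frac1{1+q}\sum_{z\in G_-}E_p(z)=0.\qquad∎$$

## 6. Proof of Theorem A

The next lemma combines Jacobi's formula with the residue argument familiar from Ax [A].

**Lemma 11.** *Let $W$ be an invertible complex matrix with nonzero entries. Suppose that all the numbers $\rho_{ij}=W_{ij}(W^{-1})_{ji}$ are algebraic. Then*
$$\sum_{i,j}\rho_{ij}\otimes[W_{ij}]=1\otimes[\det W]\qquad\text{in }\overline{\mathbb Q}\otimes_{\mathbb Q}\mathcal T.$$

*Proof.* Let $F$ be the field generated over $\overline{\mathbb Q}$ by the entries. Write the difference of the two sides as $\sum_lc_l\otimes[f_l]$, with $f_l\in F^\times$ and the $c_l$ linearly independent over $\mathbb Q$.

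Suppose that some $f_l$, say $f_1$, is transcendental. Extend it to a transcendence basis of $F$, and let $F'$ be an algebraic closure of the field generated by the other basis elements. By Puiseux's theorem, $F$ embeds over $\overline{\mathbb Q}$ in $F'((X))$ with $\operatorname{ord}f_1\ne0$. Jacobi's formula reads
$$\frac{(\det W)'}{\det W}=\sum_{i,j}\rho_{ij}\frac{W_{ij}'}{W_{ij}}.$$
Taking residues at $X=0$ gives $\operatorname{ord}\det W=\sum\rho_{ij}\operatorname{ord}W_{ij}$. The map $\operatorname{ord}$ induces a linear form on the $\mathbb Q$-span of $[F^\times]$ in $\mathcal T$. Hence $\sum_lc_l\operatorname{ord}f_l=0$, contradicting the independence of the $c_l$. ∎

**Proposition 12.** *If $c\in G_+$ and $4c\ne0$, then $\nu(2c)=0$.*

*Proof.* **Step 1: an orthogonal system.** For $\xi,\xi'\in Y$, let $E_{\xi,\xi'}$ be the function $E_p$ for a balanced lift $p$ of
$$(c+\xi,\ c-\xi,\ -c+\xi',\ -c-\xi').$$
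If $\xi\neq\xi'$ in $Y$, the pairwise sums $\pm2c$ and $\pm\xi\pm\xi'$ are nonzero. Also $2p_1+2p_2\equiv4c\ne0$. So Theorem 10 gives
$$\sum_{z\in Y}\mu(z)E_{\xi,\xi'}(z)=0\qquad(\xi\ne\xi').\tag{17}$$

Let $n(\xi,z)$ be the number of sign choices with $\pm\xi\pm z=c$. Suppose $n(\xi,z)>0$. Since $c\notin G_-$, one of $\xi,z$ lies in $G_+$, and then both do. Since $2c\ne0$, either $n=1$ and neither lies in $G_0$, or $n=2$ and exactly one does.

For $\xi=\xi'$, choose a lift that is stable under negation. Then $R=1$, $D=0$ and $k$ is constant. By (10), we may normalize
$$E_{\xi,\xi}(z)=q^{-n(\xi,z)}.$$

**Step 2: the weights.** Put $\rho(\xi,z)=q\,\mu(\xi)\mu(z)\,q^{-n(\xi,z)}$. In both cases with $n>0$, the values of $\mu$ give
$$q\,\mu(\xi)\mu(z)(q^{-n}-1)=-\frac1{q-1}.$$
The map $u\mapsto(u,c-u)$ is a bijection from $G_+$ onto the set of pairs in $Y^2$ with $n>0$; it is injective because $2c\neq0$. Hence, for any function $F$ on $Y^2$,
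$$\sum_{\xi,z}\rho(\xi,z)F(\xi,z)=q\sum_{\xi,z}\mu(\xi)\mu(z)F(\xi,z)-\frac1{q-1}\sum_{u\in G_+}F(u,c-u).\tag{18}$$

Let $q',q''$ be the other conjugates of $q$. Since $q_{\mathbb R}>1$, we have $|G_\pm|=(q\mp1)(q'\mp1)(q''\mp1)$. So (12) gives
$$\sum_{z\in Y}\mu(z)=1+q'q''=1+q^{-1}.$$
By (18),
$$\sum_z\rho(\xi,z)=(q+1)\mu(\xi)-\frac{\#\{u\in G_+:u=\pm\xi\}}{q-1}=1.\tag{19}$$
For the last equality, note that the count is 2, 0 or 1 according as $\xi$ lies in $G_+\smallsetminus G_0$, $G_-\smallsetminus G_0$ or $G_0$. Since $\rho$ is symmetric, its column sums also equal 1.

**Step 3: the matrix.** Define square matrices indexed by $Y$:
$$W(\xi,z)=E_{\xi,0}(z),\qquad \widetilde W(z,\xi')=\mu(z)\frac{E_{0,\xi'}(z)}{E_{0,0}(z)}.$$
By Proposition 9, $E_{\xi,0}E_{0,\xi'}$ is proportional to $E_{\xi,\xi'}E_{0,0}$. Hence
$$W(\xi,z)\widetilde W(z,\xi')=C(\xi,\xi')\,\mu(z)E_{\xi,\xi'}(z),\qquad C(\xi,\xi')\in\mathbb C^\times.$$
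By (17) and (19), $W\widetilde W$ is diagonal, with nonzero entries $C(\xi,\xi)/(q\mu(\xi))$. So $W$ is invertible, and
$$W(\xi,z)\,W^{-1}(z,\xi)=\rho(\xi,z)\in K.$$

Put $\beta(\xi,z)=\sum_{\pm,\pm}\nu(c\pm\xi\pm z)$. By (11), $[W(\xi,z)]$ equals $\beta(\xi,z)$ plus a function of $\xi$ plus a function of $z$. The row and column sums of $\rho$ equal 1, so Lemma 11 gives
$$\sum_{\xi,z}\rho(\xi,z)\otimes\beta(\xi,z)\in1\otimes\mathcal T.\tag{20}$$

**Step 4: evaluation.** We compute (20) using (18) and (12). Since $\nu$ is odd, it sums to zero over every finite subgroup of $K/L$. So $\sum\nu(c+\xi+z)$ vanishes over $G_+\times G_+$, over $G_+\times G_-$ and over $G_-\times G_+$. Over $G_-\times G_-$, Lemma 5 with $\alpha=1+q$ gives
$$|G_-|\sum_{y\in G_-}\nu(c+y)=|G_-|\,\nu(2c).$$
Next,
$$\beta(u,c-u)=\nu(2c)+\nu(0)+\nu(2u)+\nu(2c-2u),$$
and the sum of this over $u\in G_+$ is $|G_+|\,\nu(2c)$. Therefore (20) says that
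$$\kappa\otimes\nu(2c)\in1\otimes\mathcal T,\qquad\text{where}\quad\kappa=\frac{q\,|G_-|}{(q+1)^2}-\frac{|G_+|}{q-1}.$$

**Step 5: $\kappa$ is irrational.** Suppose $\kappa\in\mathbb Q$. The rational polynomial
$$\kappa(X+1)^2(X-1)-|G_-|X(X-1)+|G_+|(X+1)^2$$
vanishes at the cubic irrational $q$. So it equals $\kappa\chi_q(X)$, where $\chi_q$ is the minimal polynomial of $q$. Now $\chi_q(\pm1)=-|G_\pm|$. Evaluating at $X=1$ gives $\kappa=-4$, while evaluating at $X=-1$ gives $\kappa=2$. This is a contradiction.

Thus $1$ and $\kappa$ are linearly independent over $\mathbb Q$, which forces $\nu(2c)=0$. ∎

*Proof of Theorem A.* Let $z\in K/L$. If $2z=0$, then $\nu(z)=0$ because $\nu$ is odd. Otherwise write $z=2c$, so that $4c\ne0$. Replace $q$ by a positive power that fixes $c$. This only multiplies $\nu$ by a positive integer, so Proposition 12 gives $\nu(z)=0$. Hence $\nu=0$, and Lemma 6 applies. ∎

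## 7. Smoothed values and zeta values

We keep the notation $q=\varepsilon^{-1}$, with no condition on $q_{\mathbb R}$. The case $N=1$ of Theorem B is trivial, so let $N>1$.

Call a pair $(a,b)$ of independent positive forms *good* if $a(L)=b(L)=\mathbb Z$ and $V=L+\mathbb Z\gamma/N$. In that case $a(V)=b(V)=\mathbb Z$, and we put
$$F_{a,b}(w)=\Gamma_{a,b}(w;L)^N/\Gamma_{a,b}(w;V).$$
The pair attached to an admissible $h$ is good, and $\mathbf\Gamma(h)=F_{a,b}(h)^{-1}$.

We use the Dedekind eta quotient
$$P(\tau)=\prod_{n\ge1}\frac{(1-e(n\tau))^N}{1-e(Nn\tau)}.$$
Its 24th power has weight $12(N-1)$ on $\Gamma_0(N)$. If $(N,6)=1$, then $P$ itself has weight $(N-1)/2$ on $\Gamma_0(N)$, with character the Jacobi symbol $\left(\frac{\cdot}{N}\right)$ [O, Theorem 1.64].

### Proof of Theorem B(1)

Theorem A, applied to $L$ and to $V$, shows that $F_{a,b}(h)/F_{a,b}(0)$ is algebraic. It remains to compute $F_{a,b}(0)$.

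Write $L\cap\ker a=\gamma(\mathbb Z+\mathbb Z\tau_a)$ and $L\cap\ker b=\gamma(\mathbb Z+\mathbb Z\tau_b)$, with $\tau_a,\tau_b$ in the upper half-plane. At $w=0$, the factors of (2) with $a(\delta)b(\delta)\ne0$ cancel in pairs $\pm\delta$. This leaves
$$\Gamma_{a,b}(0;L)=\prod_{n\ge1}\frac{1-e(n\tau_b)}{1-e(n\tau_a)},\qquad\text{and hence}\qquad F_{a,b}(0)=\frac{P(\tau_b)}{P(\tau_a)}.$$

Multiplication by $q$ maps $\ker b$ to $\ker a$ and preserves $L$ and $V$. So $\tau_b$ is the image of $\tau_a$ under a matrix in $\Gamma_0(N)$ whose bottom row $(m,j)$ satisfies $q=m\tau_a+j$. Moreover, $q$ acts on $V/L$ as multiplication by $j$. It follows that $F_{a,b}(0)^{24}=q^{12(N-1)}$, which is algebraic. ∎

If $(N,6)=1$, the same computation gives
$$F_{a,b}(0)=\left(\frac jN\right)q^{(N-1)/2}.\tag{21}$$
This value is independent of $a$. Its square was computed in [G, Appendix B].

### Proof of Theorem B(2)

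Assume $(N,6)=1$, and put $r(u)=(1-e(u))^N/(1-e(Nu))$. This function is even, because $N$ is odd. For any good pair $(a,b)$, formula (2) becomes
$$F_{a,b}(w)=\prod_{\delta\in L/\mathbb Z\gamma}r\Bigl(\frac{w-\delta}\gamma\Bigr)^{1_{b(\delta)\le0}-1_{a(\delta)\le0}}.\tag{22}$$
Its divisor is $\tilde d_b-\tilde d_a$, where $\tilde d_a=(N1_L-1_V)1_{a\le0}$.

Consider the elliptic function $\Theta_a(w)=\prod_{n\in\mathbb Z}r(w/\gamma+n\tau_a)$. Its divisor is $(N1_L-1_V)1_{a=0}$, and its leading coefficient at 0 is $N^{-1}(2\pi i/\gamma)^{N-1}P(\tau_a)^2$. Changing the second member $b$ of the good pair changes the basis $(\gamma\tau_a,\gamma)$ by an element of $\Gamma_0(N)$. So $\Theta_a$ depends only on $a$.

Choose $t\in L$ with $a(t)=1$, and put $\Delta_a(\lambda,w)=(\Theta_a)_{a(\lambda)}(w)$ for $\lambda\in L$. Then
$$\Delta_a(\lambda+\lambda',w)=\Delta_a(\lambda,w)\Delta_a(\lambda',w+\lambda),\qquad \Delta_{a\circ q}(\lambda,w)=\Delta_a(q\lambda,qw).$$
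Shifting $\delta$ in (22) gives
$$F_{a,b}(w+\lambda)=F_{a,b}(w)\,\Delta_a(\lambda,w)/\Delta_b(\lambda,w).\tag{23}$$

Let $h$ and $h'=h+v$ be admissible, with $v\in L$, and let $a,a'$ be their forms. Put $F=F_{a,a\circ q}$ and $F^*=F_{a',a'\circ q}$.

We first find $a''$ such that $(a,a'')$ and $(a'',a')$ are both good. Choose a basis $e_1,e_2,e_3$ of $V$ with $L=\langle e_1,e_2,Ne_3\rangle$, and write forms in the dual coordinates. The vectors $(a_1,a_2)$ and $(a_1',a_2')$ are nonzero modulo each prime $\ell\mid N$. Since $\mathbb P^1(\mathbb F_\ell)$ has more than two points, there are coprime integers $m_1,m_2$ such that $a_1m_2-a_2m_1$ and $a_1'm_2-a_2'm_1$ are prime to $N$. Take $a''=\pm(m_1,m_2,0)$, with the sign that makes it positive. The cross products $a\times a''$ and $a'\times a''$ have third coordinate prime to $N$, so each generates $V/L$. Both pairs are therefore good.

Put $J=F_{a,a''}F_{a'',a'}$. By (23),
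$$J(w+\lambda)=J(w)\Delta_a(\lambda,w)/\Delta_{a'}(\lambda,w).$$
Hence $F(w)J(qw)/(F^*(w)J(w))$ is $L$-periodic, and so it is constant. By (21), its value at 0 is 1. Using (23) again, we get
$$F^*(w+v)=F(w)\,\frac{J(qw)}{J(w)}\,\frac{\Delta_{a'}(v,w)}{\Delta_{a'}(qv,qw)}.\tag{24}$$

Put $\lambda=qh-h\in L\cap\ker a$. Then $\lambda+qv-v=qh'-h'$ lies in $\ker a'$. For $w=h+u$, we have $qw=(h+qu)+\lambda$. Therefore
$$\frac{J(qw)}{\Delta_{a'}(qv,qw)}=\frac{J(h+qu)}{\Delta_{a'}(\lambda+qv,h+qu)}=\frac{J(h+qu)}{\Delta_{a'}(v,h+qu)}.$$
With $J_1=J/\Delta_{a'}(v,\cdot)$, equation (24) becomes
$$F^*(h'+u)=F(h+u)\,\frac{J_1(h+qu)}{J_1(h+u)}.$$
Finally, $\operatorname{ord}_hJ_1=\tilde d_{a'}(h')-\tilde d_a(h)=0$, because $a(h)=a'(h')=0$ and $h\equiv h'\pmod L$. Letting $u\to0$ gives $F^*(h')=F(h)$. ∎

### Proof of Corollary C

Let $\mathcal L$ be the $\mathbb Q$-vector space of real logarithms of positive algebraic numbers.

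Suppose first that $K(\mathfrak f)$ is totally complex. Choose $\mathfrak a$ of prime norm $N\nmid6\,\mathrm N\mathfrak f$. By (3) and Theorem B(1),
$$\zeta'_{\mathfrak f}(\mathfrak{ab},0)\equiv N\zeta'_{\mathfrak f}(\mathfrak b,0)\pmod{\mathcal L}$$
for every $\mathfrak b$. If $\mathfrak a$ has order $m$ in the narrow ray class group, iteration gives $(N^m-1)\zeta'_{\mathfrak f}(\mathfrak b,0)\in\mathcal L$. Hence $\zeta'_{\mathfrak f}(\mathfrak b,0)\in\mathcal L$.

Otherwise both infinite places split in $K(\mathfrak f)$. Then every $L$-function modulo $\mathfrak f$ vanishes to order at least 2 at $s=0$, except for $\zeta_K$ when $\mathfrak f=(1)$. The class number formula gives $\zeta_K'(0)\in\mathcal L$, so the conclusion holds here too.

If $\chi$ is primitive and ramified at the real place, then $L(s,\chi)$ has a simple zero at $s=0$. So $L'(0,\chi)=\sum_{\mathfrak b}\chi(\mathfrak b)\zeta'_{\mathfrak f}(\mathfrak b,0)$ is a nonzero linear form in logarithms of algebraic numbers, with algebraic coefficients. By Baker's theorem [B, Chapter 2], such a number is transcendental. ∎
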